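# Chern numbers of compact complex manifolds with nef tangent or cotangent bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** A holomorphic vector bundle is nef if its tautological line bundle has metrics with arbitrarily small negative curvature. Demailly, Peternell and Schneider showed that a compact Kähler manifold with nef tangent bundle is Fano unless all of its Chern numbers vanish. We show that the Kähler hypothesis is unnecessary, and we prove the analogous statement for nef cotangent bundles. More generally, we establish the Fulton–Lazarsfeld inequalities for nef bundles on every compact complex manifold whose cotangent bundle becomes nef after a twist by a nef class.

## 1. Introduction

Let $X$ be a compact connected complex manifold of dimension $n$, with a Hermitian form $\omega$. A class $\alpha\in H^{1,1}_{BC}(X,\mathbb R)$ is *nef* if, for every $\varepsilon>0$, it has a smooth representative $\ge-\varepsilon\omega$. For a holomorphic vector bundle $E$, let $\pi:\mathbb P(E)\to X$ be its bundle of hyperplanes. The twisted bundle $E\langle\alpha\rangle$ is *nef* if $c_1(\mathcal O_{\mathbb P(E)}(1))+\pi^*\alpha$ is nef. For $\alpha=0$ this defines nefness of $E$.

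Demailly, Peternell and Schneider [DPS] extended the inequalities of Fulton and Lazarsfeld [FL] to nef bundles on Kähler manifolds. They deduced that a Kähler manifold with nef tangent bundle is either Fano or has only zero Chern numbers. This dichotomy underlies their structure theorem.

For non-Kähler $X$, even the inequality $\alpha^n\ge0$ for a nef class is a conjecture [To, Conjectures 5.1 and 5.2]. Demailly and Păun conjectured further that a nef class with $\alpha^n>0$ is big [DP, Conjecture 0.8]. The difficulty is that the Monge–Ampère masses of the almost positive representatives might grow faster than $1/\varepsilon$.

We remove the Kähler hypothesis from the dichotomy.

**Theorem 1.1.** *Let $X$ be a compact connected complex manifold with a nonzero Chern number.*

1. *If $TX$ is nef, then $X$ is a Fano manifold.*
2. *If $\Omega^1_X$ is nef, then $X$ is projective and $K_X$ is ample.*

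Thus the Euler characteristic satisfies $\chi(X)\geq 0$ whenever $TX$ is nef, and $(-1)^n\chi(X)\ge0$ whenever $\Omega^1_X$ is nef. A proof of the Campana–Peternell conjecture has been announced in [Li2]. We do not use it, but it would make $X$ rational homogeneous in (1).

Theorem 1.1 is a consequence of the following.

**Theorem 1.2.** *Assume that $\Omega^1_X\langle\beta\rangle$ is nef for some nef class $\beta$. Let $W\subset X$ be an irreducible closed analytic subset of dimension $m\ge1$.*

1. *For nef classes $\alpha_1,\dots,\alpha_m$ on $X$, we have $\int_W\alpha_1\cdots\alpha_m\ge0$.*
2. *If $L$ is a nef line bundle on $X$ with $\int_Wc_1(L)^m>0$, then $L|_W$ is big.*
3. *If $E$ is a nef bundle on $X$, then $\int_WP(c(E))\ge0$ for every Schur polynomial $P$ of degree $m$. If $W$ is not Moishezon, all Chern numbers of $E|_W$ vanish.*

The two conjectures remain open for arbitrary $X$, and we prove the second one only for line bundles.

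P. Li [Li1] proved the Chern number inequalities for Bott–Chern nonnegative bundles, and deduced that a homogeneous manifold with a nonzero Chern number is projective. Numerically flat bundles on arbitrary $X$ are treated in [CDM]. The inequality $\alpha^n\ge 0$ is known for classes with a bounded potential [To]. Both conjectures hold when $X$ has the bounded mass property [GL], [BGL]. That property is not available here: it fails on the Hopf threefold [XZ], whose tangent bundle is globally generated.

We show instead that a nef class which dominates the curvature of $TX$ has $\varepsilon$-positive potentials of oscillation $O(\log(1/\varepsilon))$ (Theorem 5.3). The masses then grow only logarithmically. In Demailly's regularization [De2], the loss of positivity is a Lelong number times the curvature of a metric on $TX$. We regularize that metric itself and iterate. Away from an analytic subset, each step halves the loss while keeping the oscillation under control. The analytic subset is treated by induction, with gluings of the kind used in [Pa], [DP] and [CT].

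## 2. Plurisubharmonic metrics on vector bundles

We normalize $dd^c$ so that $\log|z|^2$ has Lelong number one. Every bundle carries a fixed smooth Hermitian norm $|\cdot|$. We write $d_Z$ for the distance to a set $Z$, truncated at $1$, with $d_\emptyset=1$.

Let $\gamma$ be a smooth real $(1,1)$-form, not necessarily closed. A *$\gamma$-metric* on a bundle $V$ is a nonzero function $h:V\to[0,\infty)$ such that $h(\lambda\xi)=|\lambda|^2h(\xi)$ and $\log h$ is $\gamma$-psh on the total space. Equivalently, $\log h+p$ is psh for every local smooth function $p$ on the base with $dd^cp\ge\gamma$. We call $h$

- *definite* if it is continuous, and positive off the zero section;
- *Hermitian* if it is a semipositive Hermitian form on each fibre;
- *nondegenerate* if it is Hermitian, and positive definite on almost every fibre.

Let $\theta$ be a closed form on a compact connected manifold. We use the following standard facts.

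**(a)** A line bundle $L$ has a $\theta$-metric if and only if $\{\theta\}-c_1(L)$ is pseudoeffective. By Richberg's theorem, $V^*\langle\{\theta\}\rangle$ is nef if and only if $V$ has a definite $(\theta+\varepsilon\omega)$-metric for every $\varepsilon>0$.

**(b)** Hermitian metrics can be pulled back by bundle maps, and they descend to the quotient by a subbundle on which they vanish. They induce metrics on tensor and exterior products, the forms $\gamma$ being added. This is the usual calculus of Griffiths seminegative metrics, and the singular case follows by local convolution.

**(c)** Let $h_\varepsilon$ be Hermitian $(\theta+\varepsilon\omega)$-metrics with $\sup h_\varepsilon/|\cdot|^2=1$. As $\varepsilon\to0$, a subsequence converges in $L^1$ to a Hermitian $\theta$-metric. Lower bounds on Lelong numbers pass to the limit.

**Lemma 2.1.** *Fix a finite open cover $\{U_j\}$ of a compact manifold. There is a constant $C$ with the following property. Let $Y^\circ$ be open, and let $h_j$ be $\gamma$-metrics (possibly zero) on $V$ over $U_j\cap Y^\circ$, with $h_j\le e^\eta h_k$ on overlaps. Then there is a $(\gamma+C\eta\omega)$-metric $h$ over $Y^\circ$ with $h_j\le h\le e^{3\eta}h_j$.*

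*Proof.* Choose smooth $\chi_j\ge0$ with compact support in $U_j$ and $\max_j\chi_j=1$. Put $h=\max_je^{2\eta\chi_j}h_j$. Near a point outside the support of $\chi_j$, the $j$-th term may be omitted. ∎

The next lemma is a form of Berndtsson's theorem [Be]. The argument is that of [GZ].

**Lemma 2.2.** *Let $\mathcal D\subset U\times\mathbb C^r$ be pseudoconvex, let $\varphi$ be psh on $\mathcal D$, and let $x\mapsto y(x)\in\mathcal D_x$ be holomorphic. Put*
$$Q(x,v)=\sup\Big\{|df_{y(x)}(v)|^2\ :\ f\in\mathcal O(\mathcal D_x),\ \int_{\mathcal D_x}|f|^2e^{-\varphi(x,\cdot)}\le1\Big\}.$$
*Then $Q$ is a Hermitian form in $v$, and $\log Q$ is psh or identically $-\infty$.*

*Proof.* Upper semicontinuity follows from Montel's theorem and Fatou's lemma. Restrict to an analytic disc $(x(\zeta),v(\zeta))$, $|\zeta|\le 1$, and take $f$ of norm at most one over $\zeta=0$. The optimal Ohsawa–Takegoshi theorem [Bl] extends $f$ to a holomorphic family $f_\zeta$ for which the area mean of $\|f_\zeta\|^2$ is at most one. The subharmonic function $\log|df_\zeta(v(\zeta))|^2$ is at most $\log Q+\log\|f_\zeta\|^2$. Averaging and applying Jensen's inequality gives the submean inequality for $\log Q$. ∎

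Apply this with $\mathcal D=\{he^p<1\}$, $\varphi=0$ and $y=0$. A definite $\gamma$-metric $h$ on a bundle $V$ of rank $r$ then produces
$$\text{a definite Hermitian $(r+1)\gamma$-metric $\widehat h$ on }V\otimes\det V.\tag{2.1}$$
The operation $h\mapsto\widehat h$ is fibrewise, monotone and homogeneous of degree $r+1$.

Call a nef class $\{\theta\}$ *dominant* if there is a constant $C$ such that both $TX$ and $K_X$ have definite Hermitian $(C\theta+\varepsilon\omega)$-metrics for every $\varepsilon>0$.

**Lemma 2.3.** *Under the hypothesis of Theorem 1.2, put $\alpha_0=(n+1)\beta+c_1(K_X)$. Then $\alpha+\delta\alpha_0$ is dominant for every nef class $\alpha$ and every $\delta>0$.*

*Proof.* Apply (2.1) to the metrics on $TX$ given by (a). Their determinants show that $n\beta+c_1(K_X)$ is nef, so $\alpha_0$ is nef. Tensoring $\widehat h$ with a smooth metric on $K_X$ gives the required metrics on $TX$ for the class $\alpha_0$. Those on $K_X$ exist because $\alpha_0-c_1(K_X)$ is nef. Dominance is preserved by scaling and by adding nef classes. ∎

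## 3. The tangent bundle along a polar subset

In Sections 3–5 we fix a dominant class $\{\theta\}$ on $X$. Pullbacks of $\theta$ are again written $\theta$.

A closed analytic subset $Z\subsetneq X$ is *$\theta$-polar* if there is $C\ge1$ such that, for every $\varepsilon>0$, some $(C\theta+\varepsilon\omega)$-psh function $\varphi$ satisfies
$$C\log d_Z^2-O(1)\le\varphi\le\log d_Z^2+O(1).\tag{3.1}$$
The bounded terms may depend on $\varepsilon$. We also declare $X$ to be $\theta$-polar.

Let $Y$ be a compact connected manifold mapping to $X$. An analytic subset of $Y$ is *controlled* if, for some $C$, there is a $C\theta$-psh function on $Y$ with positive Lelong number at each of its points. Finite unions of controlled sets are controlled, and so are their preimages under modifications.

**Lemma 3.1.** *A nonempty $\theta$-polar set $Z$ has an irreducible component $Z_1$ with a resolution $\mu:Y\to Z_1$ such that*

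1. *$S=\mu^{-1}(Z_{\rm sing})$ is controlled, and $\mu$ is an isomorphism outside $S$;*
2. *$K_Y$ has a $C\theta$-metric for some $C$.*

*Proof.* If $Z=X$, take $Y=X$ and use (c). Otherwise take $\varphi$ as in (3.1).

For $x\in Z$, let $s(x)\le n$ be the supremum of the numbers $s$ for which $e^{-s\varphi}$ is integrable near $x$. Put $s=\sup_{x\in Z}s(x)+1/(2C)$. Then $e^{-s\varphi}$ is integrable near no point of $Z$.

The set of $x\in Z$ with $s(x)>s-1/C$ is open and nonempty, so it contains a smooth point $x_0$ of $Z$. By (3.1), $d_Z^2e^{-s\varphi}$ is integrable near $x_0$. Along a sequence $\varepsilon\to0$, the points $x_0$ lie on one component $Z_1$, say of codimension $k$. If $Z_1$ is a point, we are done.

Construct $\mu$ by blowing up smooth centres over the singular locus of $Z_1$, so that the image of $d\mu$ saturates to a subbundle $T'\subset\mu^*TX$. Put $N=\mu^*TX/T'$.

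Choose a smooth function $b$ with $\gamma=\theta+dd^cb+\varepsilon\omega\ge0$. There is $C_1$, independent of $\varepsilon$, such that $\psi=s(\varphi-Cb)$ is $C_1\gamma$-psh and $TX$ has a definite Hermitian $C_1\gamma$-metric $h$. Take finitely many coordinate balls $U_j'\Subset U_j$, with the $U_j'$ covering $X$, and smooth functions $p_j$ satisfying
$$C_1\gamma\le dd^cp_j\le C_1\gamma+\varepsilon\omega .$$
For $\sigma\in\mathbb R$, let $Q_j(x,v,\sigma)$ be the form of Lemma 2.2 at the point $x$, for the weight $\psi+p_j$ and the domain
$$B_j(x,\sigma)=\{y\in U_j:\ h(x,y-x)<e^{-\sigma}\}.$$

By that lemma, $\log Q_j(x,v,\operatorname{Re}\tau+p_j(x))$ is psh in $(x,v,\tau)$. In particular, $\log Q_j$ is convex in $\sigma$. It is nondecreasing, and the Cauchy estimates give $Q_j=O(e^{(n+1)\sigma})$ as $\sigma\to\infty$. Hence its slope lies in $[0,n+1]$.

The domain $\{\operatorname{Re}\tau+p_j<\sigma\}$ is pseudoconvex, because $p_j$ is psh. Apply Kiselman's minimum principle [Ki] on it to $\log Q_j-(n+1)\operatorname{Re}\tau$. This shows that $\log Q_j(\cdot,\cdot,\sigma)+(n+1)p_j$ is psh for each fixed $\sigma$. Thus $q_j=e^{-p_j}Q_j$ is an $(n+2)(C_1\gamma+\varepsilon\omega)$-metric, which we regard as a metric on $TX\otimes K_X^{-1}$.

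All the functions $f$ that occur in the definition of $Q_j$ vanish on $Z$. For $x\in Z$, therefore, $q_j(x,\cdot)$ measures the intrinsic first derivative at $x$ of holomorphic $n$-forms on $B_j(x,\sigma)$, normed with the weight $\psi+p_j-p_j(x)$. As $\sigma\to\infty$, the weights of two charts differ by $o(1)$, and
$$B_j(x,\sigma+o(1))\subset B_l(x,\sigma)$$
uniformly on $U_j'\cap U_l'$. The slope bound gives $q_j\le e^{o(1)}q_l$ over $Z\cap U_j'\cap U_l'$.

The forms $\mu^*q_j$ descend to $N\otimes\mu^*K_X^{-1}$. For large $\sigma$ they are positive definite there at $x_0$, since local equations of $Z$ have finite norm. Lemma 2.1, applied to their determinants, gives a $C_2(\theta+\varepsilon\omega_Y)$-metric on
$$M=\det N\otimes\mu^*K_X^{-k}.$$
Here $\omega_Y$ is a Hermitian form on $Y$, and $C_2$ is independent of $\varepsilon$.

If $f_1,\dots,f_k$ vanish on $Z$, then $df_1\wedge\dots\wedge df_k$ vanishes on $Z_1\cap Z_{\rm sing}$. Indeed, where this form is nonzero, $Z$ lies in a manifold of the same dimension as $Z_1$. By the Cauchy estimates, the logarithm of our metric has Lelong number at least one along $S$. By (c), $M$ has a $C_2\theta$-metric with the same property.

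Dominance and (c) give $C\theta$-metrics on $\det T'$ and on $\mu^*K_X$. Hence they give one on $M^{-1}=\det T'\otimes\mu^*K_X^{k+1}$. Multiplying the metrics on $M$ and $M^{-1}$ shows that $S$ is controlled. Finally,
$$K_Y=M\otimes\mu^*K_X^{k+1}\otimes\mathcal O(R),$$
where $R$ is an effective divisor supported in $S$. Siu's decomposition gives a $C\theta$-metric on $\mathcal O(R)$, which proves (2). ∎

**Lemma 3.2.** *After enlarging the controlled set $S$ and blowing up smooth centres over it, $\mu^*TX$ has a filtration by subbundles whose quotients $G_i$ have the following property. For some $C$, both $G_i$ and $\det G_i^{-1}$ have nondegenerate $C\theta$-metrics. Property (2) of Lemma 3.1 is preserved.*

*Proof.* The last assertion follows from Siu's decomposition, as above. We argue by induction on the rank $r$ of a subbundle $V\subset\mu^*TX$ for which $\det V^{-1}$ has a $C\theta$-metric. The bundle $\mu^*TX$ itself is of this kind.

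By dominance and (c), $V$ has a Hermitian $C\theta$-metric $h$. We claim that its kernel agrees almost everywhere with a saturated coherent subsheaf $V'$ of rank $r'<r$.

On the bundle of lines in $V$, let $\Gamma$ be the analytic set where $(h/|\cdot|^2)^{-r}$ is not locally integrable. By the theorems of Fubini and Ohsawa–Takegoshi, for almost every $y$ the fibre $\Gamma_y$ is the nonintegrability locus of the restricted function. That locus is the projectivization of $\ker h_y$. The annihilator of the direct image of $\mathcal I_\Gamma(1)$ is the required sheaf $V'$.

The determinant of the form induced by $h$ on $V/V'$ extends across codimension two to a $C\theta$-metric on $\det(V/V')$. So $(\det V')^{-1}$ has a $C\theta$-metric.

The locus where $V'$ is not a subbundle is the zero set of a section of $\Lambda^{r'}V\otimes(\det V')^{-1}$. Measure this section with the definite $(C\theta+\varepsilon\omega_Y)$-metrics of $V$ and apply (c). This shows that the locus is controlled.

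Blow up over that locus so that $V'$ becomes a subbundle. Then $h$ is nondegenerate on $G=V/V'$. Both $\det G^{-1}=\det V'\otimes\det V^{-1}$ and $(\det V')^{-1}=\det G\otimes\det V^{-1}$ have $C\theta$-metrics. The induction hypothesis now applies to $V'$. ∎

## 4. An iterated regularization

Keep $Z$, $\mu:Y\to Z_1$, $S$ and the $G_i$ as above, and assume that $m=\dim Y\ge1$. Let $\mathcal V$ be the finite list of bundles
$$\mathcal O_Y,\qquad K_Y,\qquad G_i,\qquad\det G_i^{-1}.$$

We will repeatedly use the following observation. Suppose that $h\le|\cdot|^2$ is Hermitian on $V$, and that $h'\le|\cdot|^2$ is a metric on $\det V^{-1}$. Then
$$h\ge e^u|\cdot|^2,\qquad\text{where }e^u=(\det h)\,h'.\tag{4.1}$$

Each $V\in\mathcal V$ has a nondegenerate $t_V\theta$-metric $h_V^0$, and $\det V^{-1}$ has a $C\theta$-metric. For $K_Y^{-1}$ this follows from dominance and (c). Add the functions given by (4.1) and a function controlling $S$. We obtain a $t_{\mathcal O}\theta$-psh function $u_0\le 0$, with $t_{\mathcal O}\ge1$ and positive Lelong numbers along $S$, such that
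$$e^{u_0}|\cdot|^2\le h_V^0\le|\cdot|^2 .$$
We take $h^0_{\mathcal O}=e^{u_0}$.

Let $E_a$ be the set where the Lelong number of $u_0$ is at least $a$. These sets are analytic by Siu's theorem, so $E_a$ is stationary as $a$ increases to a given positive value. Hence for every small $c''>0$ there are $0<c_0<c'<c<c''$ with
$$\Sigma:=E_{c''}=E_{c_0}\supset S.$$
Put $Y^\circ=Y\setminus\Sigma$ and $\ell=K\log(2/d_\Sigma)$. For large $K$ and all $0<r\le1$,
$$u_0\le c''\log d_\Sigma^2+O(1),\qquad\sup_{B(y,r)}u_0\ge c'\log r^2-\tfrac12\ell(y),\qquad|\Lambda^md\mu|^2\ge e^{-\ell}.\tag{4.2}$$

The first inequality follows from the convexity in $\log r$ of suprema of psh functions on balls. The third is Łojasiewicz's inequality.

For the second, choose an integer $N$ with $c_0+m/N\le c'$. Take local generators $f_i$ of the ideal defined by the integrability of $|f|^2e^{-Nu_0}$. By Ohsawa–Takegoshi, $\log\sum|f_i|^2\ge Nu_0-O(1)$. So the derivatives of the $f_i$ of order at most $Nc_0$ have no common zero outside $\Sigma$. By the Cauchy estimates, the squares of these derivatives at $y$ are
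$$O\big(r^{-2Nc_0-2m}\exp(N\sup\nolimits_{B(y,r)}u_0)\big).$$
Łojasiewicz's inequality bounds the sum of these squares from below, which gives the claim.

Fix a Hermitian form $\omega_Y\ge\mu^*\omega$ so large that $|\cdot|^2$ is a $(\tau\theta+\frac12\omega_Y)$-metric on each $V\in\mathcal V$ for $0\le\tau\le t_V+1$. The constants $t$ and $M$ will be chosen below, with $ct\le1$. Put $\tau_V=t_V+ct$.

An *$(\varepsilon,D,\Lambda)$-system* is a family of locally Lipschitz definite $(\tau_V\theta+\varepsilon\omega_Y)$-metrics $H_V$ over $Y^\circ$, for $V\in\mathcal V$, such that
$$-D-\ell\le\log\frac{H_V}{|\cdot|^2}\le0,\qquad\Big|\nabla\log\frac{H_V}{|\cdot|^2}\Big|\le\Lambda e^{M\ell}.$$
The gradient is taken on the bundle of lines in $V$.

**Lemma 4.1.** *One can choose $t$, $c$, $M$ and a constant $C'$ with the following property. Suppose we are given an $(\varepsilon,D,\Lambda)$-system with $\varepsilon\le\frac12$ and $D\ge1+\log(1/\varepsilon)$. Suppose we are also given a $(\theta+\varepsilon\omega_Y)$-psh function $b$ on $Y^\circ$ with*
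$$0\le b\le D,\qquad|\nabla b|\le\Lambda e^{M\ell}.$$
*Then there is an $\big(\varepsilon/2,\ D/2+C',\ C'(\Lambda+e^{C'D})\big)$-system $H'$ which also satisfies*
$$\log H'_{\mathcal O}\le(c''-c)\log d_\Sigma^2+C'D.\tag{4.3}$$

*Proof.* The order of the choices matters. Constants $C$ are independent of $c,M,\varepsilon,D,\Lambda$. In Step 1 they are also independent of $t$, because $\tau_V\le t_V+1$. Constants $C'$ may depend on $c$, but not on $M,\varepsilon,D,\Lambda$. Put $w=D+\ell$.

*Step 1: a Hermitian metric on $\Omega^1_Y$.* Call a Hermitian metric $h$ over $Y^\circ$ *admissible* if it is an $(s\theta+C\varepsilon\omega_Y)$-metric for some *level* $s\in[0,C]$, and
$$e^{-Cw}\le h/|\cdot|^2\le1,\qquad|\nabla\log(h/|\cdot|^2)|\le C(\Lambda e^{M\ell}+e^{Cw}).$$
We rescale by constants of size $e^{O(D)}$ without comment. Admissibility is preserved by tensor and exterior products.

Suppose that $V$ has a metric with these bounds which need not be Hermitian, and that $\det V^{-1}$ has an admissible metric. Then (2.1) gives an admissible metric on $V$. In all these operations, the horizontal Lipschitz bound follows from monotonicity and homogeneity in a local frame. The vertical bound holds for any Hermitian form with the stated eigenvalues. In particular, each $G_i$ has an admissible metric.

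Consider a step $0\to A\to W\to G\to0$ of the filtration, with admissible metrics $h_A$ and $h_G$. By (4.1), $h_G\ge e^u|\cdot|^2$ with $e^u$ admissible. Take local holomorphic retractions $\pi_j:W\to A$ and put
$$h_j=e^{sb}h_G+\varepsilon^2e^u\,h_A\circ\pi_j,$$
where $s\ge0$ makes the levels of the two terms equal. Since $\pi_j-\pi_k$ factors through $G$, we have $h_j\le e^{C\varepsilon}h_k$. Lemma 2.1 and the preceding paragraph give an admissible metric on $W$.

Thus $\mu^*TX$ has an admissible metric. By (4.2), so do $TY$ and $\Omega^1_Y=\Lambda^{m-1}TY\otimes K_Y$. Using (4.1) again, we obtain admissible metrics $h_\Omega$ on $\Omega^1_Y$ and $h_V$ on each $V\in\mathcal V$, and an admissible function $e^u$, such that
$$h_\Omega\ge e^u|\cdot|^2,\qquad h_V\ge e^u|\cdot|^2.$$
Fix $t$ larger than the bounds obtained for the levels of $e^uh_\Omega$ and of the $h_V$.

*Step 2: definition of the new metrics.* Fix $V\in\mathcal V$. Let $\eta$ be a fixed small multiple of $\varepsilon$, to be chosen in Step 4. Put $\gamma=t\theta+C\varepsilon\omega_Y$ and
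$$g=\eta^2e^{s(b-D)+u}h_\Omega,\qquad\kappa=e^{s'b}h_V,\qquad\vartheta=tb+s'D.$$
Here $s,s'\ge0$ are chosen so that $g$ is a $\gamma$-metric and $\kappa$ is a $(t_V\theta+\gamma)$-metric. The function $\vartheta$ is $\gamma$-psh. It satisfies $0\le\vartheta\le CD$ and $e^{-\vartheta}\kappa\le|\cdot|^2$. The largest and smallest eigenvalues $\lambda_\pm$ of $g$ satisfy
$$\lambda_+\le\eta^2,\qquad\lambda_+^2\le\eta^2\lambda_-,\qquad\lambda_+|\cdot|^2\le\eta^2\kappa,\qquad\lambda_-\ge e^{-Cw}.\tag{4.4}$$

For $\rho<0$, consider the ellipsoid
$$\mathcal E(y,\rho)=\{v\in T_yY:\ |\langle v,\cdot\rangle|^2\le e^\rho g(y,\cdot)\}.$$
Fix finitely many charts, slightly larger than the sets of a cover $\{U_j\}$, on which $V$ is trivial and $t_V\theta=dd^cq_j$. For $y\in U_j\cap Y^\circ$, define
$$F_j(y,\xi,\rho)=\log\Big(\sup_{v\in\mathcal E(y,\rho)}h_V^0(y+v,\xi)\,e^{q_j(y+v)-q_j(y)}+e^\rho\kappa(y,\xi)\Big),$$
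$$\Psi_j(y,\xi)=\inf_{\rho<-\vartheta(y)}\big(F_j(y,\xi,\rho)-c\rho\big).$$

*Step 3: curvature.* Let $p$ be a local smooth function with $dd^cp\ge\gamma$. We claim that $F_j(y,\xi,\operatorname{Re}\tau+p(y))+q_j(y)$ is psh in $(y,\xi,\tau)$. The term involving $\kappa$ has psh logarithm, so only the supremum needs attention. It is upper semicontinuous.

Take a closed analytic disc with parameter $\zeta$, and let $G_\zeta$ be the form $e^{\operatorname{Re}\tau+p}g$ along it. We argue as in [CS]. The Wiener–Masani factorization for Lipschitz data (see [CG]) gives a holomorphic invertible matrix $P(\zeta)$, continuous on the closed disc, with $G_\zeta=|P(\zeta)\,\cdot|^2$ on the circle. For each constant vector $a$, the function $G_\zeta(P(\zeta)^{-1}a)$ is subharmonic. Hence $G_0\le|P(0)\,\cdot|^2$.

Every vector of the central ellipsoid is therefore of the form ${}^tP(0)a$ with $|a|\le1$. The holomorphic vector $v(\zeta)={}^tP(\zeta)a$ lies in the ellipsoids over the circle, and it stays small inside the disc by the maximum principle. The submean inequality for $\log h_V^0+q_j$ along $(y(\zeta)+v(\zeta),\xi(\zeta))$ proves the claim.

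The domain $\{\operatorname{Re}\tau+p+\vartheta<0\}$ is pseudoconvex. By Kiselman's minimum principle, $\Psi_j+q_j+cp$ is psh. So $e^{\Psi_j}$ is a $(\tau_V\theta+cC\varepsilon\omega_Y)$-metric.

*Step 4: change of charts.* A change of coordinates moves $y+v$ by $O(|v|^2)$. By (4.4), this is $O(\eta)$ times the smallest semiaxis $(e^\rho\lambda_-)^{1/2}$ of the ellipsoid.

A change of trivialization alters $\xi$ at $y+v$ by $O(|v||\xi|)$. The square of this error is $O(\eta^2e^\rho\kappa(y,\xi))$. Also $q_j(y+v)-q_j(y)=O(\eta)$. Since $\sqrt{h_V^0}$ is a seminorm bounded by $|\cdot|$, we obtain
$$F_j(y,\xi,\rho-C\eta)\le F_k(y,\xi,\rho)+C\eta.$$
Hence $|\Psi_j-\Psi_k|\le C\eta$, where $C$ depends only on the charts and the $q_j$. Choose $\eta/\varepsilon$ so small that the loss in Lemma 2.1 is at most $\varepsilon\omega_Y/4$. If $cC\le\frac14$, the $e^{\Psi_j}$ patch to a $(\tau_V\theta+\frac\varepsilon2\omega_Y)$-metric.

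*Step 5: size.* Let $|\xi|=1$. By (4.2) and (4.4),
$$F_j-c\rho\ge(c-c')|\rho|-cCw-\ell/2.\tag{4.5}$$
Letting $\rho\to-\vartheta$ gives $\Psi_j\le C+cCD$.

Now fix $c''$, and with it $c$, so small that $ct\le1$ and $cC\le\frac14$ for all the constants $C$ above. Subtract a constant $C+cCD$ from the logarithm of the patched metric. The result $H'_V$ satisfies
$$-D/2-\ell-C\le\log(H'_V/|\cdot|^2)\le0.$$
For $V=\mathcal O_Y$, the choice $\rho=\log d_\Sigma^2-\vartheta-1$ and (4.2) give (4.3).

*Step 6: gradient.* By (4.5), the infimum may be restricted to $\rho\ge-C'w$. Put $J=C(\Lambda e^{M\ell}+e^{C'w})$. Let $(y',\xi')$ be at a sufficiently small distance $\delta$ from $(y,\xi)$. For such $\rho$,
$$y'+\mathcal E(y',\rho-J\delta)\subset y+\mathcal E(y,\rho),\qquad\rho-J\delta<-\vartheta(y').$$
Since $e^\rho\kappa\ge e^{-C'w}$ on unit vectors, it follows that
$$F_j(y',\xi',\rho-J\delta)\le F_j(y,\xi,\rho)+J\delta .$$
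Thus $|\nabla\Psi_j|\le CJ$, and patching preserves this bound. Choosing $M\ge C'$ completes the proof. ∎

We say that $\theta$ is *log-nef near* a closed set $Z\subset X$ if there is a constant $C$ with the following property. For every $\varepsilon\in(0,\frac12]$, there is a locally Lipschitz $(\theta+\varepsilon\omega)$-psh function $b$ on $\{d_Z<\varepsilon^C\}$ with
$$|b|\le C\log(1/\varepsilon),\qquad|\nabla b|\le\varepsilon^{-C}.$$

**Proposition 4.2.** *Let $Z$ be a nonempty $\theta$-polar set. There are a closed analytic subset $Z'\subsetneq Z$ and a constant $C\geq 1$ with the following property. For each $\varepsilon\in(0,\frac12]$, there are a number $R$ and a locally Lipschitz $(\theta+\varepsilon\omega)$-psh function $A$ on*
$$\mathcal T=\{d_Z<e^{-R}d_{Z'}^{\,C}\}$$
*such that*
$$C\log d_{Z'}-R\le A\le C^{-1}\log d_{Z'}+R,\qquad|\nabla A|\le e^Rd_{Z'}^{-C}.\tag{4.6}$$
*If $\theta$ is log-nef near $Z'$, one can take $R=O(\log(1/\varepsilon))$.*

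*Proof.* Let $Z'$ be the union of $\mu(\Sigma)$ and the components of $Z$ other than $Z_1$. Then $\mu^{-1}(Z')=\Sigma$, and $\mu$ identifies $Y^\circ$ with $Z\setminus Z'$. We first construct a function $a$ with the required properties on $Z\setminus Z'$. If $Z_1$ is a point, take $\Sigma=\emptyset$ and $a=0$. Constant factors in front of $\varepsilon$ are harmless.

The reference metrics form a system for $\varepsilon=\frac12$. Apply Lemma 4.1 successively for $\varepsilon=2^{-j}$. At each stage, nefness provides a smooth function $b$, and we enlarge $D$ and $\Lambda$ to accommodate it.

If $\theta$ is log-nef near $Z'$, we choose $b$ more carefully. Put $L=\log(1/\varepsilon)$. By pullback, there is a $(\theta+\varepsilon\omega_Y)$-psh function $b_0$ on $\{d_\Sigma<\varepsilon^C\}$ with $|b_0|=O(L)$ and $|\nabla b_0|\le e^{O(L)}$. The function $a_0=\tau_{\mathcal O}^{-1}\log H_{\mathcal O}$ is $(\theta+\varepsilon\omega_Y)$-psh, and $a_0\ge-D-O(L)$ where $d_\Sigma\ge\varepsilon^C/2$.

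For large $C_1$, the function $\max(a_0,\,b_0-D-C_1L)$ therefore extends by $a_0$ to $Y^\circ$. Its oscillation is at most $D+O(L)$. After adding a constant, we take it as $b$. The parameters of the successive systems then satisfy
$$D_{j+1}\le\tfrac12D_j+O(j),\qquad\Lambda_{j+1}\le C'\big(\Lambda_j+e^{O(D_j+j)}\big).$$
Hence $D_j=O(j)$ and $\Lambda_j\le e^{O(j)}$.

The map $\mu$ was obtained by blowing up smooth centres. So there is a function $\chi\le0$, smooth outside $S$ and with logarithmic poles along exceptional divisors, such that $C\mu^*\omega+dd^c\chi\ge\omega_Y$ outside $S$. Put $a=a_0+\varepsilon\chi$. This function is $(\theta+C\varepsilon\omega)$-psh on $Z\setminus Z'$. It satisfies (4.6) by (4.2), (4.3) and Łojasiewicz's inequality.

It remains to extend $a$ to a neighbourhood. Write $d'=d_{Z'}$. Apply Łojasiewicz's inequality to the Jacobian minors of local equations of $Z$, and then the implicit function theorem. For each $x\in Z\setminus Z'$ this gives a holomorphic map
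$$\pi_x:B(x,2r(x))\to Z\setminus Z',\qquad r(x)=d'(x)^C/C,$$
which is $C$-Lipschitz and fixes the points of $Z$. Let $q$ be a potential of $\theta$ on this ball, taken from a fixed finite collection. Put
$$a_x(y)=a(\pi_xy)+q(\pi_xy)-q(y),\qquad A(y)=\sup_{x:\ |y-x|\le r(x)}\big(a_x(y)-\varepsilon|y-x|^2\big).$$
Each term is $(\theta+C\varepsilon\omega)$-psh, because $\theta+dd^ca_x=\pi_x^*(\theta+dd^ca)$.

If $z\in Z$ is a point nearest to $y$, then
$$|a_x(y)-a(z)|\le Ce^Rd'(y)^{-C}d_Z(y).$$
Restrict $y$ to a set $\{d_Z<\varepsilon e^{-R}d'^{\,C_2}/C_2\}$ with $C_2$ large. There the error is less than $\varepsilon r(x)^2/20$, and each term with $|y-x|\ge r(x)/2$ is smaller than the term with $x=z$. So $A$ is locally the supremum of a fixed, uniformly Lipschitz family of $(\theta+C\varepsilon\omega)$-psh functions. It has the required properties after enlarging $C$ and replacing $R$ by $R+O(L)$. ∎

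## 5. Potentials of logarithmic oscillation

Let $Z$ and $Z'$ be as in Proposition 4.2.

**Lemma 5.1.** *The set $Z'$ is $\theta$-polar.*

*Proof.* If $Z=X$, then $\mathcal T=X\setminus Z'$, and $2CA$ extends across $Z'$ to a function satisfying (3.1).

Otherwise let $\varphi$ satisfy (3.1) for $Z$, with constant $C_0$. Where $d_Z\ge\frac12e^{-R}d_{Z'}^C$, we have
$$\varphi\ge2C_0C\log d_{Z'}-O(1).$$
Put $N=2C_0C^2$, and let $b$ be a smooth $(\theta+\varepsilon\omega)$-psh function. For a large constant $B$, which may depend on $\varepsilon$, consider
$$\Phi=\max\big(\varphi+(N-C_0)b,\ NA-B\big)$$
on $\mathcal T$. By (4.6), the first term is the larger one where $d_Z\ge\frac12e^{-R}d_{Z'}^C$. So $\Phi$ extends by that term to $X\setminus Z'$.

The extension is $(N\theta+N\varepsilon\omega)$-psh. It lies between $NC\log d_{Z'}-O(1)$ and $\log d_{Z'}^2+O(1)$. It therefore extends across $Z'$ and satisfies (3.1). ∎

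**Lemma 5.2.** *If $\theta$ is log-nef near $Z'$, then it is log-nef near $Z$.*

*Proof.* Put $L=\log(1/\varepsilon)$. Let $b$ be the given function on $\{d_{Z'}<\delta_1\}$, where $\delta_1=e^{-O(L)}$. Take $A$ with $R=O(L)$.

By the lower bound in (4.6), we can subtract a constant of size $O(L)$ from $b$ so that $b<A$ on $\mathcal T\cap\{\delta_1/2\le d_{Z'}<\delta_1\}$. By the upper bound, there is $\delta_2=e^{-O(L)}$, with $\delta_2<\delta_1/4$, such that $A<b$ on $\mathcal T\cap\{d_{Z'}\le2\delta_2\}$. Choose $\delta_3=e^{-O(L)}$ so that $\{d_Z<\delta_3,\ d_{Z'}>\delta_2\}\subset\mathcal T$.

On $\{d_Z<\delta_3\}$, take

- $b$ where $d_{Z'}<2\delta_2$;
- $\max(b,A)$ where $\delta_2<d_{Z'}<\delta_1$;
- $A$ where $d_{Z'}>\delta_1/2$.

These definitions agree on overlaps. The resulting function is $(\theta+\varepsilon\omega)$-psh, has size $O(L)$, and has gradient at most $e^{O(L)}$. ∎

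**Theorem 5.3.** *Let $\{\theta\}$ be a dominant class on a compact complex manifold $X$. There is a constant $C$ such that, for every $\varepsilon\in(0,\frac12]$, some smooth function $\varphi_\varepsilon$ satisfies*
$$\theta+dd^c\varphi_\varepsilon\ge-\varepsilon\omega,\qquad|\varphi_\varepsilon|\le C\log(1/\varepsilon).$$

*Proof.* Starting from $X$, Proposition 4.2 and Lemma 5.1 produce a strictly decreasing chain of $\theta$-polar sets. Since $X$ is compact, the chain ends at the empty set, near which $\theta$ is trivially log-nef. Applying Lemma 5.2 along the chain shows that $\theta$ is log-nef near $X$. Richberg's theorem replaces the resulting continuous functions by smooth ones, at the cost of doubling $\varepsilon$. ∎

## 6. Proofs of Theorems 1.1 and 1.2

The conclusion of Theorem 5.3 is preserved under pullback by holomorphic maps of compact manifolds. It gives the following control of masses.

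**Lemma 6.1.** *Let $\theta_1,\dots,\theta_m$ satisfy the conclusion of Theorem 5.3 on a compact Hermitian manifold $(Y,\omega)$ of dimension $m$. Put $\beta_{i,\varepsilon}=\theta_i+dd^c\varphi_{i,\varepsilon}+\varepsilon\omega\ge0$. Then*
$$\lim_{\varepsilon\to0}\int_Y\beta_{1,\varepsilon}\wedge\dots\wedge\beta_{m,\varepsilon}=\int_Y\theta_1\wedge\dots\wedge\theta_m.$$

*Proof.* Locally, $\beta_{i,\varepsilon}\le dd^c(\varphi_{i,\varepsilon}+C|z|^2)$. By the Chern–Levine–Nirenberg inequalities, every product of these forms has mass $O(\log^m(1/\varepsilon))$. By Stokes' theorem, the right-hand side equals $\int_Y\bigwedge_i(\beta_{i,\varepsilon}-\varepsilon\omega)$. The two integrals therefore differ by $O(\varepsilon\log^m(1/\varepsilon))$. ∎

*Proof of Theorem 1.2.* Let $Y\to W$ be a resolution, and let $\alpha_0$ be as in Lemma 2.3.

(1) Theorem 5.3 and Lemma 6.1 give $\int_W\prod_i(\alpha_i+\delta\alpha_0)\ge0$ for every $\delta>0$. Let $\delta\to0$.

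(2) Take $\{\theta_1\}=c_1(L)+\delta\alpha_0$ and $\{\theta_2\}=\delta\alpha_0$. On $Y$, the form $\Theta=\beta_{1,\varepsilon}-\beta_{2,\varepsilon}$ is a curvature form of $L$. Let $Y(\le1)$ be the set where $\Theta$ is nondegenerate with at most one negative eigenvalue. The pointwise inequality for differences of semipositive forms (see [De3, Chapter 8]) gives
$$\int_{Y(\le1)}\Theta^m\ge\int_Y\big(\beta_{1,\varepsilon}^m-m\,\beta_{1,\varepsilon}^{m-1}\wedge\beta_{2,\varepsilon}\big).$$
By Lemma 6.1, the right-hand side tends to $\int_Wc_1(L)^m+O(\delta)$ as $\varepsilon\to0$. This is positive for small $\delta$. Demailly's holomorphic Morse inequalities [De1] then show that $L$ is big on $Y$.

(3) If $W$ is Moishezon, choose $Y$ projective and apply [DPS, Theorem 2.5]. Assume now that $W$ is not Moishezon.

Let $\pi:F\to X$ be the complete flag bundle of $E$, and let $L_1,\dots,L_r$ be the determinants of the tautological quotients of $\pi^*E$. They are nef [DPS, Propositions 1.14 and 1.15]. Put $H=\sum c_1(L_i)$.

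The bundle $\Omega^1_F$ has a filtration whose quotients are $\pi^*\Omega^1_X$ and line bundles given by differences of two Chern roots $c_1(L_i)-c_1(L_{i-1})$. Each quotient becomes nef after twisting by $\pi^*\beta+2H$. Extensions of nef bundles are nef, and the proof in [DPS, Proposition 1.15] is unaffected by a twist. So $F$ satisfies the hypothesis of the theorem.

The variety $W_F=\pi^{-1}(W)$ is not Moishezon, since it maps onto $W$. Let $N$ be its dimension. By (1) and (2), $\int_{W_F}H^N=0$. By (1) again, every monomial of degree $N$ in the $c_1(L_i)$ has integral zero on $W_F$.

Let $P$ be any polynomial of weighted degree $m$. The class $\pi^*P(c(E))\,H^{N-m}$ is a linear combination of such monomials. Its integral over $W_F$ is a positive multiple of $\int_WP(c(E))$, because $H$ is ample on the fibres of $\pi$. Hence $\int_WP(c(E))=0$. ∎

*Proof of Theorem 1.1.* If $\Omega^1_X$ is nef, Theorem 1.2 applies with $\beta=0$. If $TX$ is nef, then so are $K_X^{-1}$ and $\Omega^1_X\otimes K_X^{-1}=\Lambda^{n-1}TX$, and it applies with $\beta=c_1(X)$.

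In either case $X$ is Moishezon, by Theorem 1.2(3). Write $E$ for the nef bundle $TX$ or $\Omega_X^1$. On a projective modification of $X$, all Chern numbers of $E$ lie between $0$ and $c_1(E)^n$ [DPS, Corollary 2.6]. Hence $c_1(E)^n>0$.

Suppose that $TX$ is nef. A Moishezon manifold with nef tangent bundle is projective [DPS, Theorem 4.1]. A projective manifold with nef tangent bundle and $c_1^n>0$ is Fano [DPS, Proposition 3.10].

Suppose that $\Omega^1_X$ is nef. Then $X$ contains no rational curve, since a nef bundle on $\mathbb P^1$ has no nonzero map to $\mathcal O(-2)$. A Moishezon manifold without rational curves is projective [BCHM, Corollary 1.4.6]. The bundle $K_X$ is nef and big, hence semiample. The exceptional locus of the map to the canonical model is covered by rational curves [Ka], so it is empty. Therefore $K_X$ is ample. ∎
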